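\documentclass[oneside,english]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PR}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\Top}{\mathrm{Top}}
\DeclareMathOperator{\osc}{osc}

\title{Power law decay of avalanches in the planar Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an avalanche of the stationary Abelian sandpile on $\Z^2$ reaches distance $r$ with probability at most $Cr^{-c}$. Power law upper bounds for its area and its number of topplings follow. The proof exhibits a function of local height patterns which barely changes during a wave of topplings, and which nevertheless separates stationary configurations from those carrying a large wave. The separation comes from a renormalization argument, in which Fomin's determinant formula re-emerges at large scales for a spanning tree conditioned on such patterns.
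\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the Abelian sandpile on the square lattice, proposed by Bak, Tang, and Wiesenfeld~\cite{BTW} as a system which produces power laws without the tuning of any parameter. We show that the radius, the area, and the number of topplings of a stationary avalanche all obey power law upper bounds. Together with the known lower bounds, this places each of the three tails between two negative powers. Along the way, we prove that the location of the root of a uniform spanning tree can be detected from a sparse sample of local patterns.

The two results are outlined next, with references to their statements in the main text.

\subsection{Tails of the stationary avalanche}

A sandpile assigns a number of grains to each vertex of the box $\Lambda_n=[-n,n]^2\cap\Z^2$. A vertex with at least four grains topples by sending one to each neighbor, and grains leaving the box are lost. Adding grains at random and stabilizing defines a Markov chain, whose stationary measure $\nu_n$ is uniform on the recurrent sandpiles~\cite{Dhar}. As $n\to\infty$, these measures converge to a measure $\nu$~\cite{AJ}. Add one grain at the origin. We denote by $\Av$ the set of vertices that topple, by $\Rad$ its radius, and by $\Top$ the total number of topplings.

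\begin{thm*}[Theorem~\ref{thm:main}]
There are constants $c,C>0$ such that, for all $r\ge1$,
\[
\nu(\Rad>r)\le Cr^{-c},\qquad \nu(|\Av|>r)\le\nu(\Top>r)\le Cr^{-c}.
\]
\end{thm*}

Let us compare this with earlier work. In dimensions $d\ge3$, avalanches are finite~\cite{JR} and obey power law upper bounds~\cite{BHJ}. See~\cite{Hut} for the exponents when $d\ge5$, and~\cite{LLS} for recent bounds when $d=3$. These upper bounds split the avalanche into waves~\cite{IKP} and sum over the waves. In the plane, the expected number of waves that reach any given distance diverges with the size of the box, so this method gives nothing.

For $d=2$, Bhupatiraju, Hanson, and J\'arai~\cite{BHJ} proved $\nu(\Rad\ge r)\ge r^{-3/4+o(1)}$ and $\nu(|\Av|\ge r)\ge r^{-3/8+o(1)}$. They also obtained a power law upper bound for avalanches with at most $k$ waves, with an exponent depending on $k$. Even the finiteness of planar avalanches was established only recently, by Bou-Rabee~\cite{BR}, who proved
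\[
\nu(\Rad>r)\le C(\log r)^{-a}
\]
for some $a>0$. Theorem~\ref{thm:main} replaces the logarithm by $r$. In particular, the four planar exponents tabulated in~\cite{BHJ}, whose positivity was open, are strictly positive whenever they exist. Our exponent is very small, and we do not determine the true one. The value $1/2$ for the radius was predicted in~\cite{PKI}.

\subsection{Detecting the root of a spanning tree}

Orient the wired uniform spanning tree of $\Lambda_n$ towards the boundary. In each of a family of well separated $6\times6$ boxes, record whether the tree shows one of four fixed local patterns, and keep each record with probability $1/2$. Call the result $Y$. The same data can be read from a forest with a second root at the origin, in which a given vertex $y$ is attached to the origin. The likelihood ratio of the two laws of $Y$ is $G^Y(y,0)/G(y,0)$, where $G$ is the Green's function and $G^Y$ a conditional version of it.

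\begin{thm*}[Theorem~\ref{thm:root}]
For $|y|$ large and $n\ge|y|^2$, the boxes can be placed so that
\[
\E\sqrt{G^Y(y,0)/G(y,0)}\le|y|^{-c}.
\]
\end{thm*}

Critical models conditioned on local measurements are studied from a physical viewpoint in~\cite{NJ}.

\subsection{Steps of the proof}

The patterns in question are \emph{diodes}, which act on the rest of the sandpile like a single directed edge. Logic gates in sandpiles are classical~\cite{MN}. We insulate ours by minimal subconfigurations, as in~\cite{MD,JW}. Since waves preserve the uniform measure on every directed graph, the changes that one wave causes in different boxes are exactly orthogonal. Suitable averages of functions of $Y$ are therefore almost conserved. By Theorem~\ref{thm:root}, an avalanche which reaches $y$ must then contain polynomially many waves, whereas the expected number of waves is only logarithmic.

Theorem~\ref{thm:root} is delicate, because the information in $Y$ neither grows nor decays with the scale, so a constant factor lost at each scale would ruin it. If all arrows in the boxes were revealed, the conditioned tree would be that of a Markov chain, and Fomin's formula~\cite{Fomin} would hold exactly. Conditioning on the absence of a pattern destroys this structure. We measure the failure of Fomin's formula and show that it contracts under renormalization (Proposition~\ref{prop:defect}). This lets us carry from scale to scale, with summable losses, an inequality between the information in $Y$ and the quadratic variation of a martingale (Proposition~\ref{prop:sum}).

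\subsection{Organization of the article}

Section~\ref{sec:waves} treats diodes and proves the almost conservation law. Sections~\ref{sec:cells}--\ref{sec:RG} concern spanning forests only. They contain, respectively, deterministic estimates, a regularity theory for the conditioned walks, and the renormalization. The two theorems are proved in Section~\ref{sec:proofs}.

We write $|\cdot|$ for the maximum norm, $\partial A$ for the outer vertex boundary, $rQ$ for the dilation of a square about its center, and $\Delta f(v)=\frac14\sum_{w\sim v}f(w)-f(v)$. A function with $\Delta f=0$ is \emph{discrete harmonic}. The Harnack inequality and derivative estimates for such functions are used without comment.

\section{Waves and diodes}\label{sec:waves}

After recalling the relation of forests and waves to Markov chains, we construct the diodes. The main result of this section is Proposition~\ref{prop:cons}.

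\subsection{Chains and forests}

A \emph{chain} $P$ is a finite Markov chain which almost surely reaches a set of absorbing states, its \emph{roots}. Let $G$ be its Green's function, and let $Z(P)=\det(I-P)$, the determinant being over the non-root states. Let each non-root state $v$ independently choose an \emph{arrow} with law $P(v,\cdot)$. By the matrix-tree theorem, no cycle appears with probability $Z(P)$. Conditioning on this gives the \emph{forest measure} of $P$, which is sampled by Wilson's algorithm~\cite{Wil}. We write $\PR_V$ for the forest measure of simple random walk absorbed on $\partial V$.

Given the arrows $t$ at some states, the forest is that of the chain $P^t$ which follows these arrows deterministically. If $F$ is $P$-harmonic, then $F(y)$ is the expected value of $F$ at the root of $y$. Whenever a chain is modified, we keep the values of $F$ at the roots, and we mark $F$ and $G$ in the same way as the chain. For a possibly randomized function $Y$ of $t$, set
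\[
F^Y=\E[F^t\,|\,Y],\qquad G^Y=\E[G^t\,|\,Y].
\]

If $F$ is the probability of absorption in a set of roots, then $Z(P)F(y)=Z(P')$, where $P'$ sends all the other roots to $y$. Likewise, $Z(P)G(y,v)=Z(P')$, where $P'$ sends all roots to $y$ and has $v$ as its root. Identities and inequalities for $Z$ thus carry over to $ZF$ and $ZG$.

\subsection{The wave map}

Let $\Gr$ be a finite directed multigraph with some roots, and let $D$ assign non-negative integers to its other vertices. Ignite some of the roots, and let a non-root vertex $v$ burn as soon as more than $D(v)$ of its outgoing edges lead to burnt vertices. Call $D$ \emph{burnable} if igniting all the roots burns everything. There are as many burnable configurations as spanning forests oriented towards the roots~\cite{PS}.

Suppose that there are two roots, $0$ and $s$. Let $W(D)$ be the set burnt by igniting only $0$, and let $W^-(D)$ be the complement of the set burnt by igniting only $s$. With $\deg(v,A)$ the number of edges from $v$ to $A$, and $W=W(D)$, define
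\[
TD(v)=\begin{cases}D(v)+\deg(v,W^c)&\text{if }v\in W,\\ D(v)-\deg(v,W)&\text{if }v\notin W.\end{cases}
\]

\begin{lem}\label{lem:T}
The map $T$ permutes the burnable configurations, and $W^-(TD)=W(D)$. The number of burnable $D$ with $W(D)=W$ equals the number of forests in which $W$ is the component of $0$. The same holds for $W^-$.
\end{lem}

\begin{proof}
Let $D_1$ and $D_2$ range over the burnable configurations of the graphs induced on $W$ and $W^c$. The burnable $D$ with $W(D)=W$ are exactly the pairs $(D_1,\,D_2+\deg(\cdot,W))$. Those with $W^-(D)=W$ are exactly the pairs $(D_1+\deg(\cdot,W^c),\,D_2)$.
\end{proof}

Take for $\Gr$ the box $\Lambda_n$, with its exterior collapsed to $s$. A sandpile is recurrent if and only if $D=3-(\text{number of grains})$ is burnable with the single root $s$~\cite{Dhar}. Such a $D$, restricted to $\Lambda_n\setminus\{0\}$, is also burnable with the roots $0$ and $s$. If the origin has three grains, the avalanche consists of the waves $W(D),W(TD),W(T^2D),\dots$, one for each toppling of the origin~\cite{IKP,BHJ}.

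Let $\mu$ give to each two-rooted burnable configuration, and to each two-rooted forest, the mass that $\nu_n$ gives to a recurrent sandpile. Then $\mu$ is $T$-invariant, and it dominates the distribution of the configuration that starts the first wave. Its total mass is
\begin{equation}\label{eq:mass}
|\mu|=G(0,0)/4\le C\log n .
\end{equation}
By Dhar's formula~\cite{Dhar}, this is also the expected number of waves.

\subsection{Diodes}

Let $B=\{0,1,2,3\}^2$, $a=(-1,1)$, and $b=(4,2)$. The \emph{channel} consists of the six vertices
\[
(0,1),\ (1,1),\ (2,1),\ (1,2),\ (2,2),\ (3,2).
\]
Put $D=1$ at $(2,2)$ and $D=0$ on the rest of the channel. The other ten vertices of $B$ form the \emph{insulation}. Order them in any way, and for each of them let $D(v)$ be three minus the number of its neighbors that come later in this order.

By induction on the time of burning, an insulating vertex burns only after all its earlier neighbors and all its neighbors outside the insulation. It thus never helps to burn a vertex outside the insulation. Fire crosses the channel from $a$ to $b$, but fire coming from $b$ stops at $(3,2)$. Finally, $B$ burns entirely once $\partial B$ has burnt. Hence \emph{prescribing this pattern is equivalent to deleting $B$ and adding one edge directed from $b$ to $a$}: outside $B$, the same vertices burn, whichever roots are ignited.

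The forests of this modified graph correspond bijectively to the forests of $\Gr$ with the following pattern. The arrows in $B$ form one fixed tree leading to $a$, and no arrow enters $B$ except possibly that of $b$. This pattern is determined by the arrows in the \emph{test box} $\{-1,\dots,4\}^2$.

Consider any family of disjoint, non-adjacent translates of the test box in $\Lambda_{n-1}\setminus\{0\}$, indexed by $z$. For a configuration or a forest, let $\omega_z\in\{1,2,3,4\}$ record which of the four rotations of the pattern occupies $B_z$, with $\omega_z=0$ if none does.

\begin{lem}\label{lem:exch}
The law of $\omega$ under $\nu_n$ is its law under $\PR_{\Lambda_n}$. Moreover, let $A$ be any set of indices, and put $\omega^A_z=\omega_z(D)$ for $z\in A$ and $\omega^A_z=\omega_z(TD)$ for $z\notin A$. Under $\mu$, the pair $(\omega^A,\,W(D)\setminus\bigcup_zB_z)$ is distributed as the pair formed by $\omega$ and the component of $0$ outside $\bigcup_zB_z$ in the two-rooted forest.
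\end{lem}

\begin{proof}
By inclusion--exclusion, it suffices to compare the counts when non-zero values are prescribed at some indices. The first claim is then immediate. For the second, let $\Gr'$ be the graph modified according to the values prescribed in $A$, and $\Gr''$ the graph modified according to all the prescribed values. The configurations with the prescribed values in $A$ are the burnable configurations of $\Gr'$. The wave map $T'$ of $\Gr'$ agrees with $T$ on $B_z$ for $z\notin A$. By Lemma~\ref{lem:T} for $\Gr'$, we may count $T'D$ instead of $D$, with $W^-$ in place of $W$. This is a count of burnable configurations of $\Gr''$, and Lemma~\ref{lem:T} for $\Gr''$ turns it into the required count of forests.
\end{proof}

\subsection{An almost conservation law}

Let $Y$ be obtained from $\omega$ by showing each coordinate with probability $\theta$, using independent coins, and hiding it otherwise. Let $Y^z$ be $Y$ with $z$ hidden, and $(Y^z,i)$ the same with the value $i$ shown at $z$. For a function $h$ of $Y$, put
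\[
\bar h(D)=\E[h(Y)\,|\,D],\qquad \partial_zh=\max_i|h(Y^z,i)-h(Y^z)|.
\]
Let $\mathcal S_z$ be the event that $\partial B_z$ meets both $W$ and $W^c$.

\begin{prop}\label{prop:cons}
For $\theta\le3/4$, we have $\mu\big[(\bar h\circ T-\bar h)^2\big]\le C\sum_z\mu\big[(\partial_zh)^2;\,\mathcal S_z\big]$.
\end{prop}

\begin{proof}
For $0\le u\le1$, let each index independently show $\omega_z(D)$ with probability $\theta(1-u)$, show $\omega_z(TD)$ with probability $\theta u$, and be hidden otherwise. Let $\phi(u)$ be the average of $h$ over these coins, so that $\phi(1)-\phi(0)=\bar h\circ T-\bar h$. Then
\[
\phi'(u)=\frac{\theta}{1-\theta}\,\E_{\mathrm{coins}}\sum_{z\text{ hidden}}X_z,\qquad X_z=h(Y^z,\omega_z(TD))-h(Y^z,\omega_z(D)).
\]
Fix the coins and two distinct hidden indices $z,z'$. The product $X_zX_{z'}$ is an alternating sum of four values of one function at vectors of the form $\omega^A$. By Lemma~\ref{lem:exch}, $\mu[X_zX_{z'}]=0$. Off $\mathcal S_z$, the wave contains all or none of $B_z\cup\partial B_z$, so $X_z=0$. Jensen's inequality and Lemma~\ref{lem:exch} now bound $\mu[\phi'(u)^2]$ by the asserted sum.
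\end{proof}

\section{Cells and the defect in Fomin's formula}\label{sec:cells}

We now study how a modification of a chain inside a square is felt outside it. The main result is Proposition~\ref{prop:mix}, which turns an approximate Fomin formula into an exact expansion.

\subsection{Modifications behind a Harnack barrier}

Let $S$ and $\Sigma\subset\Sigma^+$ be sets of non-root states of $P$, with $S\cap\Sigma^+=\emptyset$. Assume that non-negative functions harmonic off $S$ satisfy the Harnack inequality on $\Sigma^+$ with constant $H$. For a stochastic kernel $N$ from $S$ to $\Sigma$, let $P[N]$ be $P$ with its rows on $S$ replaced by $N$. Let $R(y,x)$ be the expected number of visits of $P[N]$ to $x\in S$, and put $\cN(y)=\sum_xR(y,x)$.

\begin{lem}\label{lem:shield}
For two such kernels $N,N'$ and all $w,w'\in\Sigma^+$, we have
\[
\|R(w,\cdot)-R(w',\cdot)\|_1\le3H^2,\qquad \cN'\le H\cN,\qquad F'-F=R'(N'-N)F.
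\]
In particular, with $\epsilon=\max|(N'-N)F|\le\osc_\Sigma F$, we have $|F'-F|\le H\epsilon\,\cN$ and $\osc_{\Sigma^+}(F'-F)\le3H^2\epsilon$.
\end{lem}

\begin{proof}
Let $M(w,\cdot)$ be the hitting distribution of $S$, and let $e(w)$ be the probability of never hitting $S$. Given one visit to $S$, the expected number of visits lies between $1/\max_\Sigma e$ and $1/\min_\Sigma e$. This proves the second claim.

Let $\beta$ be the maximum of the norms in the first claim. The laws of the first state in $S\cup\{\text{roots}\}$, from $w$ and from $w'$, have a common part of mass $1/H$. Thus $R=M+MNR$ gives $\beta\le2+(1-1/H)\beta+\max e/\min e$, and so $\beta\le 3H^2$. The third claim is the resolvent identity.
\end{proof}

For a starting point $y$ and a harmonic function $F$, define the quadratic variation accumulated in a set~$A$,
\[
\Gamma(A)=\sum_{v\in A}G(y,v)\sum_wP(v,w)\big(F(w)-F(v)\big)^2 ,
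\]
and put $\Theta=\cN(y)(\osc_\Sigma F)^2$.

\subsection{Cells}

A \emph{cell} is a square $U$ of side $\ell$ together with a parameter $\delta\le1/64$, where $\delta\ell$ is large. Let $U_j$ be $U$ with an outer layer of width $j\delta\ell$ removed. We call $U_{10}$ the \emph{core} and $U\setminus U_{10}$ the \emph{margin}, and we put
\[
\Sigma^+=U_2\setminus U_7,\quad \Sigma=U_4\setminus U_6,\quad V=U_5,\quad S=U_8,\quad \Xi=U_7\setminus U_9 .
\]
The symbol $C_\delta$ denotes any constant of size at most $\exp(C\delta^{-C})$.

A chain is \emph{admissible} for $U$ if it is simple random walk on $U_1$ and no other row charges $S$. It is \emph{plain} if moreover no other row charges $U_2$. For admissible chains, Lemma~\ref{lem:shield} holds with $H=C_\delta$. It also applies to chains modified inside the core, which we represent by their exit distributions $N$ from $V$. Then $\cN$ counts \emph{trips} from $S$ to $\partial V$. For all these chains and $y\notin S$,
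\begin{equation}\label{eq:theta}
\Gamma(S)\le\Theta\le C_\delta\,\Gamma(U_3).
\end{equation}
Indeed, each trip contributes at most $(\osc_\Sigma F)^2$ in expectation, which gives the first bound. For the second, fix $x\in\Sigma$ and let $X$ be the exit point from $U_3$. The function $x'\mapsto\E_{x'}(F(X)-F(x))^2$ is harmonic and dominates $(F-F(x))^2$. Its value at $x$ is therefore at least $(\osc_\Sigma F)^2/C_\delta$. A sojourn in $U_3$ contains at most $C_\delta$ trips on average, and the bound follows.

If the chain is plain and $y\notin U_1$, then $G(y,\cdot)$ is discrete harmonic near $U_3\setminus S$, and it is within a factor $C_\delta$ of $\cN(y)$ there. By Lemma~\ref{lem:shield} and the gradient estimate for $F'-F$, we conclude that
\begin{equation}\label{eq:stable}
\text{modifying the core changes $\Theta$ and $\Gamma(U_3)$ by factors of at most $C_\delta$.}
\end{equation}

\begin{lem}\label{lem:nuc}
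Let $\Omega'\subset\Omega\subset U$, where $\Omega$ contains the $\delta\ell/2$-neighborhood of $\Omega'$. There are finitely many functions $f_i$ with $|f_i|\le1$, and signed measures $\nu_i$ on $\Omega$ with $\|\nu_i\|_1\le s_i:=Ce^{-c\delta\sqrt i}$, such that $f=\sum_i\nu_i(f)f_i$ on $\Omega'$ for all $f$ discrete harmonic inside $\Omega$.
\end{lem}

\begin{proof}
Cover $\Omega'$ by $O(\delta^{-2})$ disjoint squares of side $c'\delta\ell$. In each, use Newton's formula $f(x+\xi)=\sum_\alpha\binom\xi\alpha\nabla^\alpha f(x)$. Since $|\nabla^\alpha f(x)|\le(C|\alpha|/\delta\ell)^{|\alpha|}\max_\Omega|f|$, the term $\alpha$ is at most $2^{-|\alpha|}\max_\Omega|f|$ if $c'$ is small. Represent the coefficients by measures, using the Hahn--Banach theorem, and list them by increasing $|\alpha|$.
\end{proof}

Put $\mathsf s=\sum_i\sqrt{s_i}\le C\delta^{-2}$. The sum of $\prod_{i\in I}\sqrt{s_i}$ over sets $I$ of size $m$ is at most $(C\delta^{-2})^me^{-c\delta m^{3/2}}$. Consequently,
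\begin{equation}\label{eq:series}
\sum_I(C_\delta|I|)^{4|I|}\prod_{i\in I}\sqrt{s_i}\le C_\delta'.
\end{equation}

For an acyclic choice $t$ of arrows in the core, let $N_t$ be the exit distribution of $P^t$ from $V$. Let $N_\emptyset$ be that of simple random walk. Taking Schur complements onto the complement of $V$, we see that the forest measure of an admissible chain satisfies
\begin{equation}\label{eq:schur}
\PR(t)=\PR_V(t)\,Z(P[N_t])/Z(P[N_\emptyset]).
\end{equation}

\begin{lem}\label{lem:comp}
For admissible $P$ and any kernels $N,N'$ from $S$ to $\Sigma$, we have $Z(P[N'])\le C_\delta Z(P[N])$. In particular, the law of the core arrows is within a factor $C_\delta$ of their law under $\PR_V$.
\end{lem}

\begin{proof}
The ratio of the two determinants is $\det(I-(N'-N)R)$. Since $N'-N$ annihilates constants, we may subtract one row of $R$ from all its rows. Expand the columns by Lemma~\ref{lem:nuc} with $\Sigma\subset\Sigma^+$. By Lemma~\ref{lem:shield}, the principal minor indexed by $I$ is at most $|I|!\,(6H^2)^{|I|}\prod_Is_i$. Now use~\eqref{eq:series}.
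\end{proof}

\subsection{The defect}

An \emph{exit kernel} is a convex combination of the kernels $N_t$. For two random exit kernels, define
\[
d(N,N')=\sup\,(m!)^{-3}\Big|\,\E\det\big(Nf_j(x_i)\big)_{i,j=1}^m-\E\det\big(N'f_j(x_i)\big)_{i,j=1}^m\Big|\le2 .
\]
The supremum is over $m\ge1$, points $x_i\in\Xi$, and functions $f_j$ on $\partial V$ with $|f_j|\le1$.

Fomin's formula~\cite{Fomin}, in the spanning tree form of~\cite[Section~3.4]{KKP}, says that $d(N_t,N_\emptyset)=0$ when $t$ has the law $\PR_V$. More generally, averaging over all but some fixed arrows commutes with these minors. Indeed, $Z(P^t)$ times such a minor is a coefficient of the determinant of $I-P^t$ bordered by rows for $\partial V$, and this determinant is affine in each row.

\begin{defn}
Let $Y$ be a randomized function of the core arrows. Its \emph{mean kernel} is $\bar N=\E_V[N_t\,|\,Y]$. Its \emph{defect} is $d=d(N_t,\bar N)$, where $t$ has the law $\PR_V(\,\cdot\,|\,Y)$. Both are functions of $Y$.
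\end{defn}

\begin{prop}\label{prop:mix}
For random exit kernels $N,N'$, there are kernels $N_\alpha$ from $S$ to $\Sigma$ and real numbers $c_\alpha$, with $\sum|c_\alpha|\le C_\delta\,d(N,N')$, such that for every admissible $P$,
\[
\E Z(P[N])=\E Z(P[N'])+\sum_\alpha c_\alpha Z(P[N_\alpha]).
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:nuc} to $\partial V\subset\Sigma$, obtaining $(f_i,\nu_i)$. Apply it also to the inner boundary of $S$ inside $\Xi$, obtaining $(g_j,\rho_j)$. Choose a probability measure $u$ on $\Sigma$ with $|\nu_i|\le\mathsf s\sqrt{s_i}\,u$ for all $i$. Let $N^*$ be the kernel all of whose rows equal $u$, and put $\tilde R(w,\cdot)=R^*(w,\cdot)-uR^*$. For an exit kernel $N$, expansion in principal minors and the Cauchy--Binet formula give
\[
\frac{Z(P[N])}{Z(P[N^*])}=\det(I-N\tilde R)=\sum_{|I|=|J|}(-1)^{|I|}\det(\rho_jNf_i)_{J\times I}\,\det(\nu_i\tilde Rg_j)_{I\times J}.
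\]
Let $I=\{i_1,\dots,i_m\}$ and $J=\{j_1,\dots,j_m\}$. The first determinant does not involve $P$, and its expectations for $N$ and $N'$ differ by at most $(m!)^3d(N,N')\prod_Js_j$. To treat the second, set $\epsilon_p=(2m\mathsf s\sqrt{s_{i_p}})^{-1}$ and
\[
N_\sigma=N^*+\sum_{p=1}^m\sigma_p\epsilon_p\;g_{j_p}\otimes\big(\nu_{i_p}-\nu_{i_p}(1)u\big),\qquad\sigma\in\{\pm1\}^m.
\]
These are stochastic kernels. The average over $\sigma$ of $\sigma_1\cdots\sigma_m\,Z(P[N_\sigma])$ equals
\[
(-1)^m\epsilon_1\cdots\epsilon_m\,Z(P[N^*])\det(\nu_i\tilde Rg_j)_{I\times J}.
\]
This gives the expansion, and~\eqref{eq:series} bounds the sum of its coefficients.
\end{proof}

The identity is polynomial in the rows outside $U_1$, so it also holds for the bordered determinants mentioned above.

Now let $P$ be admissible for disjoint cells $U^i$, carrying observations $Y_i$ with defects $d_i$. Let $\bar P$ be $P$ with all the mean kernels inserted. Put $\cD=\min(1,C_\delta\sum_id_i)$, with $C_\delta$ sufficiently large.

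\begin{cor}\label{cor:mix}
\emph{(a)} Suppose $\cD<1$. Up to a factor $1+O(\cD)$, the probability of $Y$ is proportional to $Z(\bar P)\prod_i\PR_{V^i}(Y_i)$. Also, $G^Y(y,v)=(1+O(\cD))\,\bar G(y,v)$ for $y\notin\bigcup S^i$ and $v\notin\bigcup U^i_1$.

\emph{(b)} Off $\bigcup S^i$, we have $F^Y-\bar F=\sum_\alpha c_\alpha(F_\alpha-\bar F)$, where $\sum|c_\alpha|\le C\cD$ and each $F_\alpha$ belongs to a chain with some other kernels inserted in the cells.

The same comparisons hold if both forests are further conditioned on an observation made outside the cells.
\end{cor}

\begin{proof}
Apply~\eqref{eq:schur} and Proposition~\ref{prop:mix} in each cell, and expand the product. By Lemma~\ref{lem:comp}, each changed kernel alters $Z$ and $ZG$ by a factor of at most $C_\delta$. The terms other than the main one therefore have relative weight at most $\prod_i(1+C_\delta d_i)-1$. If $\cD=1$, then (b) holds simply because $F^Y$ is an average of the functions $F^t$.
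\end{proof}

\section{Regularity of the conditioned walks}\label{sec:reg}

In this section we place the test boxes, and we show that the resulting chains behave like Brownian motion at most scales.

\subsection{The hierarchy}

We use large constants $\lambda$, $k_0$, and $K_0$, chosen in this order, with $K_0$ a power of two. Let $K_{k+1}$ be the largest power of two not exceeding $K_k^{1.001}$, and set
\[
\ell_0=L=K_0^{35},\qquad\ell_{k+1}=K_k\ell_k .
\]
Let $\delta_0=1/64$. For $k\ge1$, let $1/\delta_k$ be the power of two nearest to $(k+k_0)^8$. Since $K_k$ grows doubly exponentially, all constants $C_{\delta_k}$ and $C_{\delta_{k+1}}$ below are at most $K_k^{1/1000}$.

A \emph{$k$-cell} is a square of the grid of mesh $\ell_k$, with parameter $\delta_k$. An \emph{active} $0$-cell carries one test box, at its center. An active $(k+1)$-cell has its core tiled by active $k$-cells, and it carries no other test boxes. An \emph{arrangement} of level $k$ is a finite set of active $k$-cells.

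In this section and the next, $Y$ is the observation of Section~\ref{sec:waves} with $\theta=1/2$, and $t$ denotes the arrows in the test boxes. We write $d_k$ for the defect of an active $k$-cell, and $P^{(k)}$ for the chain $P$ with the mean kernels of all active $k$-cells inserted. For this chain, all squares are rounded to unions of $k$-cells.

\begin{lem}\label{lem:box}
Let $P$ be admissible for an active $0$-cell. Every acyclic $t$ has probability at least $c$. Moreover, $F^t-F=Gq_t$, where $q_t$ is supported in the test box and equals $-\Delta F^t$ there. The function $q_t$ is bounded by a constant times the oscillation of $F$ next to the box, and hence by $C\osc_\Sigma F/L$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:shield} with the test box as $S$ and the surrounding ring of vertices as $\Sigma=\Sigma^+$. The constant $H$ is absolute, and the determinants $\det(I-(N'-N)R)$ have bounded size.
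\end{proof}

In particular, $d(N_t,N_\emptyset)\le C/L$ and $d(\bar N,N_\emptyset)\le C/L$ in a $0$-cell. By Proposition~\ref{prop:mix}, the comparisons of Corollary~\ref{cor:mix} thus also hold between active and empty $0$-cells, with $C/L$ in place of the defect.

\subsection{Good annuli}

A square $Q$ of side $r$ is \emph{$\eta$-regular} for a chain if the following hold.
\begin{description}
\item[(R1)] The steps in $Q$ are shorter than $\eta r$. From each point of $\frac12Q$, the path stopped on leaving $Q$ can be coupled with Brownian motion so that, with probability at least $1-\eta$, the two stay within $\eta r$ of each other up to a time change.
\item[(R2)] Non-negative harmonic functions on $Q$ satisfy the Harnack inequality on $\frac1{10}Q$ with constant $C_0$.
\end{description}
Here $C_0$ is an absolute constant, which is determined in the proofs of Propositions~\ref{prop:reg} and~\ref{prop:regk}. Put $A(Q)=\frac\lambda{10}Q\setminus Q$. The next lemma is a compactness argument in the manner of~\cite{AL}.

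\begin{lem}\label{lem:good}
There are $\eta_0>0$ and a finite family of squares in $A(Q)$, scaling with $Q$, with the following property. If all these squares are $\eta_0$-regular, in which case we call $A(Q)$ \emph{good}, then:
\begin{description}
\item[(a)] Let $u$ be harmonic in $A(Q)$, and let $I(r)$ be the smallest interval containing its values on $\partial(rQ)$. If $I(r)$ increases with $r$, then $|I(4)|\le C\lambda^{-1}|I(\lambda/20)|$. If it decreases, the same holds with the two sides exchanged.
\item[(b)] A path started in $Q$ surrounds $Q$ within $A(Q)$, before leaving $\frac\lambda{10}Q$, with probability at least $1/2$.
\item[(c)] For $y\notin\lambda Q$, we have $\Gamma(Q)\le\lambda^{-3/2}\Gamma(\lambda Q)$. Also, $\Gamma(Q)\le C\Theta_Q\le C'\Gamma(\lambda Q)$ for a quantity $\Theta_Q$ which does not depend on the rows in $Q$.
\end{description}
\end{lem}

\begin{proof}
(a) Let the family exhaust the annulus, and let $\eta_0\to0$. By (R2), normalized counterexamples are asymptotically equicontinuous. By (R1), their limits have the mean value property. It thus suffices to treat a classical harmonic function, with $Q$ of unit size.

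In the increasing case, at radius $r$ it equals $a+b\log r+O(|I(4)|/r+|I(\lambda/20)|r/\lambda)$. The inclusion $I(r)\subset I(4r)$ shows that $b$ is of the order of the error term. Taking $r$ to be a large constant, we obtain $|I(4)|\le|I(r)|\le\frac12|I(4)|+C\lambda^{-1}|I(\lambda/20)|$. The decreasing case is symmetric.

(b) This follows from (R1) when $\lambda$ is large.

(c) By (R2), Lemma~\ref{lem:shield} applies to $S=\frac\lambda{80}Q$ and $\Sigma=\partial(\frac\lambda{20}Q)$ with an absolute constant. The proof of~\eqref{eq:theta} gives $\Gamma(Q)\le\Theta\le C\Gamma(\lambda Q)$. Let $\Theta_Q$ be the value of $\Theta$ for the chain with simple random walk rows in $Q$. It is comparable to $\Theta$. By (R1), a trip from $S$ to $\Sigma$ contains on average at most $C\log\lambda$ passages from $Q$ to $\partial(4Q)$. By (a), each passage contributes at most $C\lambda^{-2}(\osc_\Sigma F)^2$. Hence $\Gamma(Q)\le C\lambda^{-2}(\log\lambda)\,\Theta\le\lambda^{-3/2}\Gamma(\lambda Q)$.
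\end{proof}

We fix $\lambda\ge2^{10}$ so large that the factor in (a) is at most $\lambda^{-0.95}$.

Say that \emph{regularity holds} for a square $Q$ if it is $\eta_0$-regular with probability at least $1-\eta_1$, for every arrangement and under the forest measure of every chain which is simple random walk on $4Q$ and has no longer jumps into it. Here $\eta_1$ is $\lambda^{-10^5}$ divided by the size of the family in Lemma~\ref{lem:good}.

Conditioning on arrows preserves this class of measures. Therefore, in any range of scales in which regularity holds,
\begin{equation}\label{eq:one}
\PR\big[A(Q)\text{ is not good}\,\big|\,\text{arrows and coins outside }\tfrac\lambda2Q\big]\le\lambda^{-10^5}.
\end{equation}
Revealing the annuli $A(Q),A(\lambda Q),\dots$ from the outside in, we get
\begin{equation}\label{eq:LD}
\PR[\text{more than $m/20$ of $m$ consecutive annuli are not good}]\le\lambda^{-4000m}.
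\end{equation}

\subsection{The chain that follows the arrows}

\begin{prop}\label{prop:reg}
Let $\eta>0$, and let $K_0$ be large enough. Take any cell with $\delta=1/64$ and side $\ell\ge L$, any set of test boxes of an arrangement in its core, and any discrete harmonic $f$ on $V$ with $|f|\le1$. Then
\begin{equation}\label{eq:close}
\PR_V\big[\max_{U_7}|N_tf-f|>\eta\big]\le\eta .
\end{equation}
Moreover, regularity holds for $P^t$ in all squares of side at least $L$.
\end{prop}

\begin{proof}
We first show that~\eqref{eq:close}, for a small enough $\eta$, implies regularity. Given $Q$, take a cell inside $4Q$ whose core contains $2Q$. By Lemma~\ref{lem:comp}, we may work under $\PR_V$. Apply~\eqref{eq:close} to discrete approximations of finitely many harmonic polynomials. By optional stopping, the exit distribution from the center of any disc in $Q$ of a fixed small relative radius is then weakly close to uniform. Concatenating such exits gives (R1).

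For (R2), we use the planar crossing argument familiar from~\cite{YY}. Let $u\ge0$ be harmonic, and let $x,x'\in\frac1{10}Q$. By the maximum principle, a path of possible steps along which $u\ge u(x')$ leads from $x'$ to $\partial Q$. By (R1), the chain started at $x$ surrounds $\frac1{10}Q$ within $Q$ with probability at least an absolute constant $c$, and it then meets this path. Hence $u(x)\ge cu(x')$.

We prove~\eqref{eq:close} by induction on $\ell$, and we may assume that $\eta$ is small enough for the above. Let $\sigma>0$ be small, to be chosen independently of $L$. If $\ell\le L/\sigma$, freeze the boundedly many boxes one at a time. Lemma~\ref{lem:box} gives $|N_tf-f|\le C(\sigma)L^{-1}\log L$.

Now let $\ell>L/\sigma$, write $F=N_tf$, and let $y\in U_6$ be a corner of a $0$-cell. Let $Q_r$ be the square of side $r$ centered at $y$. The induction hypothesis, \eqref{eq:LD}, and Lemma~\ref{lem:good}(a) give, for $r\ge L$,
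\begin{equation}\label{eq:holder}
\PR_V\big[\osc_{Q_r}F>C(r/\ell)^{1/2}\big]\le C(r/\ell)^3 .
\end{equation}
Put $q=-\Delta F$, so that $F-f=G_Vq$. Let $F^i$ be the conditional mean of $F$ given all boxes but the $i$th. It is discrete harmonic in the $i$th box, so $q$ has conditional mean zero there. Consequently,
\[
\E\big(F(y)-f(y)\big)^2=\sum_i\E\Big[\big(F(y)-F^i(y)\big)\sum_{v\in\text{box }i}G_V(y,v)\,q(v)\Big].
\]
Let $U^i$ be the $0$-cell of the $i$th box, with center $z_i$. By Lemmas~\ref{lem:box} and~\ref{lem:shield} and by~\eqref{eq:theta}, the $i$th term is at most $CL^{-2}G_V(y,z_i)\,\E\Gamma(U^i)$. Next, $G_V(y,z_i)$ is at most a constant times the number of dyadic $r\in[L,4\ell]$ with $U^i\subset Q_r$.

We also have $\Gamma(Q_r)\le C\osc_{2Q_r}F$. To see this, apply optional stopping to $\psi(F)$, where $\psi''$ is the indicator of the smallest interval containing the values of $F$ on $2Q_r$. Combining these estimates with~\eqref{eq:holder}, we find
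\[
\E\big(F(y)-f(y)\big)^2\le CL^{-2}\sum_r\E\osc_{2Q_r}F\le CL^{-2}.
\]
Use this bound at the points of a net of mesh comparable to $\sigma\ell$, and use~\eqref{eq:holder} in between. For small $\sigma$, the probability in~\eqref{eq:close} is at most $C\sigma^{-2}(\sigma^3+\eta^{-2}L^{-2})$. Choose first $\sigma$ and then $K_0$.
\end{proof}

\subsection{The chains of mean kernels}

The following bound, with the norm taken under $\PR_V$, will be proved for every $k$ in Section~\ref{sec:RG}:
\begin{equation}\label{eq:dk}
\|d_k\|_{L^4}\le K_k^{-100}.
\end{equation}
By Lemma~\ref{lem:comp}, it then also holds, up to a factor $C_{\delta_k}$, conditionally on everything outside the cell.

\begin{prop}\label{prop:regk}
Assume~\eqref{eq:dk} up to level $k$. At scales between $\ell_kK_k^{1/5}$ and $\ell_{k+2}$, both conclusions of Proposition~\ref{prop:reg} hold for $P^{(k)}$ in place of $P^t$.
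\end{prop}

\begin{proof}
Write $K=K_k$. At most $K^5$ cells are involved, so $\E\cD\le K^{-90}$. By Markov's inequality, \eqref{eq:close} passes to $\E_V[N_tf\,|\,Y]$, with a larger but still arbitrarily small $\eta$. It then passes to the $P^{(k)}$-harmonic extension of $f$, by Corollary~\ref{cor:mix}(b) and, inside the sets $S^i$, by the maximum principle. This gives (R1) as before.

In the crossing argument, the two paths now need only visit a common $k$-cell. Both visit its outermost layer of vertices, along which the Harnack inequality holds with constant $C_{\delta_k}$. Using loops around $\frac12Q$, we obtain
\begin{equation}\label{eq:crude}
\max_{\frac12Q}u\le C_{\delta_k}u(x)\qquad\text{for }x\in\tfrac1{10}Q.
\end{equation}
For $k=0$ the constant is absolute, and (R2) follows.

For $k\ge1$, we use regularity for $P^{(k-1)}$, which is known by induction. Surround a given $k$-cell by a square of side $\ell_kK^{1/10}$. By~\eqref{eq:LD} and Lemma~\ref{lem:good}(a), except with probability $K^{-100}$, the exit distributions of $P^{(k-1)}$ from this square, started at any two points of the cell's outermost layer, are within $K^{-1/20}$ in total variation. Corollary~\ref{cor:mix}(b), used at both levels, transfers this to $P^{(k)}$ with an error $K^{-40}$, except with probability $K^{-40}$.

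Take a union bound over the cells. In view of~\eqref{eq:crude}, with high probability every $u$ then oscillates by at most $u(x)$ on the outermost layer of each cell in $\frac13Q$. Repeating the crossing argument inside $\frac13Q$ gives $u(x)\ge c\,(u(x')-u(x))$ with an absolute $c$. This is (R2).
\end{proof}

\section{Renormalization}\label{sec:RG}

We first prove that the defect contracts. We then use this to propagate a lower bound for the effect of $Y$ on harmonic functions.

\subsection{Contraction of the defect}

\begin{prop}\label{prop:defect}
The bound~\eqref{eq:dk} holds for all $k$.
\end{prop}

\begin{proof}
For $m\times m$ matrices $X$ and $E$ with bounded entries, Laplace expansion shows that $\det(X+E)$ differs from its linearization in $E$ by at most $C^mm!$ times the sum of the absolute values of the $2\times2$ minors of $E$. Linear terms cancel in the defect, so the task is to bound such minors.

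For $k=0$, Lemma~\ref{lem:box} gives $(N_t-N_\emptyset)f(x)=G_V(x,z)\sum_vq_t(v)+O(L^{-2})$ on $\Xi$, where $z$ is the center. The first term is $O(L^{-1})$, and its dependence on $x$ is fixed. The $2\times2$ minors of $N_t-N_\emptyset$, and those of its averages, are thus $O(L^{-3})$. Hence $d_0\le CL^{-3}\le K_0^{-100}$.

Assume~\eqref{eq:dk} up to level $k$, and write $K=K_k$. Consider an active $(k+1)$-cell, with the walk absorbed on $\partial V$. Let $U^i$ be its active $k$-cells, with defects $d^i$, and put $\Pi=\sum_{i\ne j}d^id^j$. Then $\|\Pi\|_{L^4}\le K^{-195}$.

\textbf{Step 1: linearization.} If two of the $d^i$ exceed $K^{-3}$, then $d_{k+1}\le2\le 2K^6\Pi$, which suffices. Assume that this is not the case. Fix points and functions as in the definition of $d_{k+1}$, and let $X$ be the corresponding matrix for $P^{(k)}$. Expand by Proposition~\ref{prop:mix} in every $U^i$. By Lemma~\ref{lem:comp}, the total weight is within a factor $C_\delta$ of $Z(P^{(k)})$. The conditional mean of the minor is therefore
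\[
\det X+\sum_{i,\alpha}c_{i\alpha}\big(\det(X+E_{i\alpha})-\det X\big)+O(C_\delta\,m!\,\Pi),\qquad\sum_\alpha|c_{i\alpha}|\le C_\delta d^i,
\]
where $E_{i\alpha}$ is the effect of changing the kernel in $U^i$ alone. The coefficients do not depend on the minor. In particular, the matrix of the mean kernel is $X+\sum c_{i\alpha}E_{i\alpha}+O(C_\delta\Pi)$.

In the $2\times2$ minors of the last sum, products coming from different cells contribute $O(C_\delta\Pi)$. It remains to bound expressions
\begin{equation}\label{eq:minor}
E(x_1)E'(x_2)-E(x_2)E'(x_1),\qquad x_1,x_2\in\Xi,
\end{equation}
where $E$ and $E'$ are the changes of two $P^{(k)}$-harmonic functions $F$ and $F'$, both bounded by one, under two changes of kernel in the same cell $U^i$.

\textbf{Step 2: a distant cell acts with rank one.} Write $\osc_i$ for the oscillation on $\Sigma^i$. By Lemma~\ref{lem:shield}, $|E|\le C_\delta\cN_i\osc_iF$ and $\osc_iE\le C_\delta\osc_iF$. Let $p$ be the probability of hitting $S^i$, and put
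\[
u=E-\frac{E(x_1)}{p(x_1)}\,p .
\]
With $e=1-p$, we have $\cN_i(x_1)\le p(x_1)/\min_{\Sigma^i}e$ and $\osc_ip\le\max_{\Sigma^i}e$. Hence $\osc_iu\le C_\delta\osc_iF$.

The function $u$ is harmonic off $S^i$, and it vanishes on $\partial V$ and at $x_1$. On the boundary of any square around $U^i$ which does not reach $\Xi$, the interval spanned by its values therefore contains zero. These intervals decrease outwards, and they contain $u(x_2)$.

The annuli around $U^i$ to which Proposition~\ref{prop:regk} applies span a ratio of scales of at least $K^{0.79}$. Let $\mathcal B_i$ be the event that more than a twentieth of them are not good. It depends only on data outside $U^i$, and its probability is at most $K^{-3000}$. Off $\mathcal B_i$, Lemma~\ref{lem:good}(a) gives $|u(x_2)|\le C_\delta K^{-0.71}\osc_iF$. The expression~\eqref{eq:minor} equals $E(x_1)u'(x_2)-u(x_2)E'(x_1)$, so it is at most
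\[
C_\delta K^{-0.71}\,\cN_i(x_1)\osc_iF\osc_iF' .
\]

\textbf{Step 3: summation.} By~\eqref{eq:theta}, $\sum_i\cN_i(x_1)(\osc_iF)^2\le C_\delta\Gamma(V)\le C_\delta$. Collecting the terms, we get
\[
d_{k+1}\le K^{-0.7}\max_id^i+C_\delta\sum_id^i\,\mathbf 1_{\mathcal B_i}+K^7\Pi .
\]
There are at most $K^2$ cells, so $\|\max_id^i\|_{L^4}\le C_\delta K^{1/2}K^{-100}$. Thus $\|d_{k+1}\|_{L^4}\le K^{-100.1}\le K_{k+1}^{-100}$.
\end{proof}

\subsection{Quadratic variation in a block}

A \emph{$k$-block} is a cell whose core is tiled by active $k$-cells, with side between $\ell_kK_k^{1/2}$ and $\ell_{k+1}$, and with parameter $\delta\ge\delta_{k+1}$. Active $(k+1)$-cells are examples.

In the rest of this section, $U$ is a $k$-block, $U^i$ are its active $k$-cells, and $K=K_k$. The chain $P$ is plain for $U$, the function $F$ is $P$-harmonic, and $y\notin U_1$. Only the test boxes of $U$ are observed. We write $\Gamma^{(j)}$ for the quadratic variation of $P^{(j)}$, and $\Gamma_0$ for the value of $\Gamma(U_3)$ for $P$ itself. By~\eqref{eq:stable}, $\Gamma^{(j)}(U_3)$ is within a factor $C_\delta$ of $\Gamma_0$. We let $\cD$ account for all defects of levels $k$ and $k-1$ in $U$, so that $\E\cD\le K^{-95}$.

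\begin{lem}\label{lem:conv}
For $k\ge1$ and $A\in\{U_3,U_{10}\}$, we have $|\Gamma^{(k)}(A)-\Gamma^{(k-1)}(A)|\le K^3\cD\,\Gamma_0$. For $k=0$, the same holds with $P$ in place of $P^{(k-1)}$ and $CK^2/L$ in place of $\cD$.
\end{lem}

\begin{proof}
We may assume $\cD<1$. Apply Corollary~\ref{cor:mix}, and Lemma~\ref{lem:shield} for $U$. On $U_2\setminus\bigcup U^i_1$, the two Green's functions agree up to a factor $1+O(\cD)$, and the difference of the two harmonic functions oscillates by at most $C_\delta\cD\osc_\Sigma F$. Together with the gradient estimate, this settles the contribution of $U_3\setminus U_7$.

For $A=U_7$ or $A=U_{10}$, normalize each harmonic function to vanish at a fixed point of $\Sigma$. Summation by parts gives, for either chain,
\[
\Gamma(A)=\frac14\sum_{v\in A,\ w\notin A,\ v\sim w}\big(G(y,v)F(w)^2-G(y,w)F(v)^2\big).
\]
Within distance $\delta_k\ell_k/2$ of $\partial A$, both $F$ and $G(y,\cdot)$ are discrete harmonic. Moreover, $G(y,\cdot)\le C_\delta K\cN(y)$ there, because the walk crosses the margin of $U$ with probability at least $1/(C_\delta K)$. The sum has $O(K\ell_k)$ terms, and each contains one lattice derivative. The two sums thus differ by at most $C_\delta K^2\cD\,\Theta$.
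\end{proof}

\begin{lem}\label{lem:margin}
For $k\ge1$, the union $\mathcal M$ of the margins of the cells $U^i$ satisfies
\[
\E\Gamma^{(k-1)}(\mathcal M)\le C\delta_k^{1/4}\,\E\Gamma^{(k-1)}(U_3).
\]
\end{lem}

\begin{proof}
Write $\Gamma=\Gamma^{(k-1)}$, and choose $m$ with $\lambda^m\le1/\delta_k<\lambda^{m+1}$. Tile $\mathcal M$ by squares $Q$ of side $\delta_k\ell_k$. For each of them, consider the annuli $A(\lambda^jQ)$ with $\lambda^{j+1}Q\subset U_9$. Let $J$ be the first index $j\ge m$ for which the annulus is good. By Lemma~\ref{lem:good}(c),
\[
\Gamma(Q)\le C\lambda^{-3g/2}\,\Theta_{\lambda^JQ},
\]
where $g$ is the number of good annuli of index less than $m$. Both $\Theta_{\lambda^jQ}$ and the goodness of $A(\lambda^jQ)$ are determined by the data outside $\frac12\lambda^jQ$. Using~\eqref{eq:one} for the annuli inside, we get
\[
\E[\Gamma(Q);\,J=j]\le C(2\lambda^{-3/2})^m\lambda^{-10^5(j-m)}\,\E\Gamma(\lambda^{j+1}Q).
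\]
For $j\ge m$, each point lies in at most $C\delta_k\lambda^{2j}$ of the squares $\lambda^{j+1}Q$. Since $2\le\lambda^{0.1}$, the sum over $Q$ and $j$ is at most $C\delta_k^{0.4}\,\E\Gamma(U_3)$. Finally, $J$ fails to exist with probability at most $K^{-1000}$, and in that case we use $\Gamma(Q)\le C_\delta\Gamma_0$.
\end{proof}

\subsection{A lower bound for the flux covariance}

For any cell, fix a smooth cutoff $\chi$ which passes from $1$ to $0$ well inside $U_5\setminus U_6$, and define the \emph{flux} $\cJ(f)=-\sum_vf(v)\Delta\chi(v)$. Then $|\cJ(f)|\le C_\delta\osc_\Sigma f$. The flux of $F^Y$ is the sum of $-\Delta F^Y$ over the test boxes of the cell. It is therefore additive over subcells, and it has mean zero. Put
\[
\cQ=\E\big[\cJ(F^Y)\,(F^Y(y)-F(y))\big].
\]

\begin{lem}\label{lem:base}
There is a number $\beta=\beta(L)\in[c,C]$ such that, for an active $0$-cell with center $z$, any plain chain, and $y\notin U_1$,
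\[
\cQ=\beta\,G(y,z)\,\|\nabla F(z)\|_2^2+O(L^{-3}\Theta).
\]
\end{lem}

\begin{proof}
Normalize $\osc_\Sigma F=1$. By Lemma~\ref{lem:box}, $\cJ(F^Y)=O(L^{-1})$ and
\[
F^Y(y)-F(y)=G(y,z)\big(\cJ(F^Y)+O(L^{-2})\big).
\]
So it suffices to compute $\E\cJ(F^Y)^2$ up to $O(L^{-3})$. By Lemma~\ref{lem:shield}, $\osc_\Sigma(F^t-F)=O(L^{-1})$. Up to $O(L^{-2})$, we may therefore compute $q_t$ for the walk absorbed on $\partial V$ with boundary values $F$. With the same error, we may then replace $F$ by its linear part at $z$. The law of $Y$ is within $O(L^{-1})$ of its law under $\PR_V$. What remains is a quadratic form in $\nabla F(z)$. It is invariant under quarter turns, so it equals $\beta\|\nabla F(z)\|_2^2$ for some $\beta\le C$.

For the lower bound, take as boundary values the horizontal coordinate $\xi$, measured from the center. With probability at least $c$, the unrotated diode is shown. Then $F^Y$ is harmonic for the graph with $B$ deleted and the edge from $b$ to $a$ added, so its flux is $\frac14(F^Y(a)-F^Y(b))$. Let $F_0$ and $G_0$ refer to the graph $V\setminus B$ without this edge, with conductances $1/4$. Then
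\[
F^Y(b)-F^Y(a)=\frac{F_0(b)-F_0(a)}{1+\frac14(G_0(b,b)-G_0(a,b))}.
\]
The denominator is bounded, since a path of bounded length joins $a$ to $b$ around $B$. The function $F_0$ is odd under reflection in the vertical axis. On the right half, $\xi$ is subharmonic for this graph, so $F_0\ge\xi$ there. The numerator is thus at least $5$.
\end{proof}

Put $\gamma=2\beta L^{-2}$, which is comparable to $K_0^{-70}$.

\begin{prop}\label{prop:sum}
Let $\tau>0$, and let $k_0$ and then $K_0$ be large enough. For every $k$, every $k$-block, and all $P,F,y$ as above,
\[
\cQ\ge\gamma\,\E\Gamma^{(k)}(U_{10})-\gamma\tau\,\E\Gamma^{(k)}(U_3).
\]
\end{prop}

\begin{proof}
We prove the inequality by induction on $k$, with a number $\tau_k$ in place of $\tau$. Let $P^i$ be $P$ with the mean kernels of level $\max(k-1,0)$ inserted everywhere except in $U^i$. This chain is plain for $U^i$. Let $\cQ^i$ be the flux covariance of $U^i$ for $P^i$. By additivity of the flux,
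\[
\cQ=\sum_i\E\big[\cJ^i(F^Y)\,(F^Y(y)-F(y))\big].
\]
In the $i$th term, condition on the observations outside $U^i$. The flux $\cJ^i(F^Y)$ still has mean zero, so $F(y)$ may be replaced by any function of these observations. Corollary~\ref{cor:mix} lets us replace both the conditional law of $Y_i$ and the function $F^Y$ by their counterparts for $P^i$. For every modification of the core of $U$, the two factors are bounded by $C_\delta\osc_\Sigma F$ and $C_\delta\cN(y)\osc_\Sigma F$. The error is therefore at most $C_\delta\Theta\,\E\cD$ for each $i$, and
\begin{equation}\label{eq:add}
\cQ=\sum_i\E\cQ^i+O(K^{-90}\Gamma_0).
\end{equation}

Let $k=0$, and evaluate $\cQ^i$ by Lemma~\ref{lem:base}. By the remark after Lemma~\ref{lem:box}, we may then replace $P^i$ by $P$, at a total cost of $\gamma K^5L^{-1}\Gamma_0$. The resulting sum $\beta\sum_iG(y,z_i)\|\nabla F(z_i)\|_2^2$ is a Riemann sum for $\gamma\Gamma(U_{10})$, with error at most $\gamma C_\delta K^{-1/2}\Gamma_0$. Lemma~\ref{lem:conv} gives the claim with $\tau_0=K_0^{-1/4}$.

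Let $k\ge1$. Each $U^i$ is a $(k-1)$-block, so the induction hypothesis applies to $\cQ^i$. The chain appearing in it is $P^{(k-1)}$. By Corollary~\ref{cor:mix}(a), we may return to the true conditional law of $Y_i$, with the same error as in~\eqref{eq:add}. Summing over $i$, we get
\[
\cQ\ge\gamma\,\E\Gamma^{(k-1)}(U_{10}\setminus\mathcal M)-\gamma\tau_{k-1}\,\E\Gamma^{(k-1)}(U_3)-CK^{-90}\Gamma_0 .
\]
Lemmas~\ref{lem:margin} and~\ref{lem:conv} now give the claim with $\tau_k=\tau_{k-1}+C\delta_k^{1/4}+K_k^{-10}$. Hence $\sup_k\tau_k\le C/k_0+CK_0^{-1/4}\le\tau$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We now fix $\eta$ and $\tau$ to be small enough absolute constants, and with them the hierarchy. Unless called absolute, constants may from here on depend on these choices.

\subsection{Detecting the root}

\begin{thm}\label{thm:root}
There is $c>0$ with the following property. For $|y|$ large and $n\ge|y|^2$, there is an arrangement in $\{|y|^{1/2}\le|v|\le|y|/2\}$ such that, under $\PR_{\Lambda_n}$ and for every $\theta\ge1/2$,
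\[
\E\sqrt{G^Y(y,0)}\le|y|^{-c}\sqrt{G(y,0)} .
\]
\end{thm}

\begin{proof}
By Jensen's inequality, it suffices to treat $\theta=1/2$. Let $M$ be a large absolute power of two. Choose $k\ge1$ with $\ell_{k+1}\le|y|/M<\ell_{k+2}$, and put $K=K_k$. Then $\ell_k\ge|y|^{1/2}$ and $K\ge|y|^c$.

Let $r_1<\dots<r_J$ be the powers of $M$ in $[\ell_kK^{1/2},\ell_{k+1}]$, so that $J\ge c\log|y|$. Let $U^j$ be the $k$-block $[10r_j,11r_j)\times[0,r_j)$, with $\delta=1/64$, and let $Y_j$ be its observation. The sequence $\mathcal L_j=G^{(Y_1,\dots,Y_j)}(y,0)$ is a martingale. We will show that each of its steps has relative fluctuations of order one.

Fix $j$. Let $P$ be the walk in $\Lambda_n$ with the mean kernels of all $k$-cells of the earlier blocks inserted, and let $F$ be its Green's function with pole at the origin. Proposition~\ref{prop:sum} applies to $F$ and $U^j$. Indeed, let the origin jump to a new root with probability $\epsilon$, divide the probability of absorption at that root by $\epsilon$, and let $\epsilon\to0$.

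We first describe $F$. The earlier blocks lie in the core of a cell $U^\circ$ centered at the origin, with $\delta=1/64$ and side comparable to $r_j/M$. The expected number of visits to the origin during a trip out of $S^\circ$ is comparable to one number $\kappa$, wherever the trip starts. Lemma~\ref{lem:shield} thus gives, with absolute constants,
\[
F(y)\asymp\kappa\,\cN^\circ(y)\asymp\kappa\,G(y,0),\qquad\osc_{\Sigma^\circ}F\le C\kappa,
\]
where $G$ is the Green's function of simple random walk in $\Lambda_n$. Interpolate smoothly across $\Sigma^\circ$ between $F$ outside and a constant inside. This shows that $F=Gq$ outside $U^\circ$, with $q$ supported in $U^\circ$ and $\|q\|_1\le C\kappa$. With $b=\sum q$, we get
\[
F(v)=b\,G(v,0)+O(\kappa/M)\qquad\text{for }r_j\le|v|\le|y|.
\]
Taking $v=y$ shows that $b\asymp\kappa$. On $U^j$, the function $F/b$ is therefore within $O(1/M)$ of a constant minus $\frac2\pi\log\|v\|_2$. Moreover, after each trip out of $S^\circ$, the chain visits $S^j$ before returning with probability at least $c$. Hence
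\begin{equation}\label{eq:flux}
b\,\cN^j(y)\ge c\,F(y).
\end{equation}

Now observe $U^j$. By~\eqref{eq:stable}, $\Gamma^{(k)}(U^j_3)\le Cb^2\cN^j(y)$. By Proposition~\ref{prop:regk} and Lemma~\ref{lem:shield}, with probability at least $1/2$ the square $2U^j$ is $\eta$-regular and $F^{(k)}-F$ oscillates by at most $C\eta b$ on $U^j_7$. On this event, each trip has a fixed positive probability of crossing a part of the core along which $F^{(k)}$ changes by $cb$. Thus $\E\Gamma^{(k)}(U^j_{10})\ge cb^2\cN^j(y)$.

The constants in the last paragraph are absolute. For small $\tau$, Proposition~\ref{prop:sum} therefore gives $\cQ\ge c\gamma b^2\cN^j(y)$. Since $|\cJ(F^{Y_j})|\le Cb$, it follows from~\eqref{eq:flux} that $\E|F^{Y_j}(y)-F(y)|\ge cF(y)$. As $F^{Y_j}(y)$ is non-negative with mean $F(y)$, this implies
\[
\E\sqrt{F^{Y_j}(y)}\le(1-c)\sqrt{F(y)} .
\]
On the event that the earlier blocks have $\cD\le K^{-50}$, Corollary~\ref{cor:mix}(a) turns this into
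\[
\E\big[\sqrt{\mathcal L_j}\,\big|\,Y_1,\dots,Y_{j-1}\big]\le(1-c/2)\sqrt{\mathcal L_{j-1}} .
\]
The event fails for some $j$ with probability at most $K^{-40}$. By the Cauchy--Schwarz inequality,
\[
\E\sqrt{\mathcal L_J}\le\big((1-c/2)^J+K^{-20}\big)\sqrt{G(y,0)} .\qedhere
\]
\end{proof}

\subsection{Toppling probabilities in a finite box}

\begin{prop}\label{prop:topple}
There is $c>0$ such that $\nu_n(y\in\Av)\le|y|^{-c}$ whenever $|y|$ is large and $|y|^2\le n\le|y|^{100}$.
\end{prop}

\begin{proof}
Take the arrangement of Theorem~\ref{thm:root}, and put
\[
h(Y)=\mu(y\in W\,|\,Y)=\frac{G^Y(y,0)}{G^Y(0,0)}\le\sqrt{G^Y(y,0)} .
\]
The identity follows from Lemma~\ref{lem:exch} and the matrix-tree theorem. The inequality holds because $h\le1\le G^Y(0,0)$. By Theorem~\ref{thm:root} and Lemma~\ref{lem:exch}, for every $\theta\ge1/2$,
\begin{equation}\label{eq:start}
\nu_n[\bar h]\le|y|^{-c_1}.
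\end{equation}
If $\bar h\le\epsilon$, then $h\le2\epsilon$ with conditional probability at least $1/2$. Therefore
\begin{equation}\label{eq:end}
\mu(y\in W,\ \bar h\le\epsilon)\le2\mu(y\in W,\ h\le2\epsilon)\le4\epsilon|\mu| .
\end{equation}

We next bound the change of $\bar h$ in one wave. Since
\[
\frac{d}{d\theta}\mu[h^2]=\sum_z\mu\big[(h(Y^z,\omega_z)-h(Y^z))^2\big],
\]
there is $\theta\in[1/2,3/4]$ for which the sum is at most $4|\mu|$. By Lemma~\ref{lem:box}, each value of $\omega_z$ has conditional probability at least $c$. For this $\theta$, we thus have $\sum_z\mu[(\partial_zh)^2]\le C|\mu|$.

In the two-rooted forest, condition on $t$ and run Wilson's algorithm from the vertices of $\partial B_z$. The first branch crosses all annuli around $B_z$ up to the scale $|y|^{1/2}$. By Lemma~\ref{lem:good}(b), each later walk hits it with probability at least $1/2$ in every good annulus. By Proposition~\ref{prop:reg} and~\eqref{eq:LD}, we get $\mu(\mathcal S_z\,|\,t)\le|y|^{-c}$, outside a set of mass $|y|^{-100}$. There are at most $|y|^2$ boxes, and $\partial_zh\le1$. Proposition~\ref{prop:cons} and~\eqref{eq:mass} now give
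\begin{equation}\label{eq:step}
\mu\big[(\bar h\circ T-\bar h)^2\big]\le|y|^{-c_2}.
\end{equation}

Suppose that $y$ topples, and fix $m$ and $\epsilon$. Then one of the following occurs:
\begin{itemize}
\item there are more than $m$ waves;
\item $\bar h>\epsilon/2$ initially;
\item one of the first $m$ waves changes $\bar h$ by more than $\epsilon/2m$;
\item one of the first $m$ waves contains $y$ and starts from a configuration with $\bar h\le\epsilon$.
\end{itemize}
The configuration that starts any given wave has a distribution dominated by $\mu$. By~\eqref{eq:mass} and \eqref{eq:start}--\eqref{eq:step},
\[
\nu_n(y\in\Av)\le\frac{|\mu|}m+\frac2\epsilon|y|^{-c_1}+\frac{4m^3}{\epsilon^2}|y|^{-c_2}+4m\epsilon|\mu| .
\]
Take $m=\lceil|y|^{\min(c_1,c_2)/10}\rceil$ and $\epsilon=m^{-2}$.
\end{proof}

\subsection{The infinite volume}

The \emph{past} of a set of vertices in an oriented tree consists of the vertices whose path to the root meets the set. We use two known facts.

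First, in the uniform spanning tree of $\Z^2$, the past of a vertex reaches distance $r$ with probability at most $Cr^{-1/3}$. This follows from~\cite{BM}, and it is used in the same way in~\cite{BR}. By Lemma~\ref{lem:comp}, it also holds under $\PR_{\Lambda_n}$ when the vertex lies in $\Lambda_{n/4}$ and $r\le n/4$.

Second, burn a sample of $\nu_n$ from the sink while keeping a set $Q$ unburnt. The final unburnt set is distributed as the past of $Q$. Given that it equals a set $A$ in the interior of the box, the law of the heights on $A$ does not depend on $n$~\cite{JW}.

\begin{thm}\label{thm:main}
There are constants $c,C>0$ such that, for all $r\ge1$ and $y\ne0$,
\[
\nu(\Rad>r)\le Cr^{-c},\qquad\nu(y\in\Av)\le C|y|^{-c},\qquad\nu(|\Av|>r)\le\nu(\Top>r)\le Cr^{-c}.
\]
\end{thm}

\begin{proof}
Let $r$ be a large integer, $n=r^9$, and $y=(\lfloor r^{1/6}\rfloor,0)$. We begin with the edge-adding argument of~\cite{BR}. If a two-rooted forest has $y\notin W$, then some edge of the segment from $0$ to $y$ leads from a vertex $v\in W$ out of $W$. Adding this edge gives a spanning tree in which $W$ is the past of $v$. Hence
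\[
\mu(y\notin W,\ W\not\subset\Lambda_r)\le C|y|\,r^{-1/3}\le Cr^{-1/6}.
\]
Treating separately the avalanches with more than $r^{1/12}$ waves, and using Proposition~\ref{prop:topple}, we get
\[
\nu_n(\Rad>r)\le\nu_n(y\in\Av)+|\mu|\,r^{-1/12}+Cr^{1/12}r^{-1/6}\le Cr^{-c}.
\]

The event $\{\Rad>r\}$ depends only on the heights in $Q=\Lambda_{r+1}$. For $A\subset\Lambda_{n/2}$, the event that $A$ is the past of $Q$ depends only on the arrows in $A\cup\partial A$. By Lemma~\ref{lem:comp}, its probability in any box larger than $\Lambda_n$ is at most $C$ times its probability in $\Lambda_n$. The two facts above therefore give
\[
\nu(\Rad>r)\le C\nu_n(\Rad>r)+Cr^2n^{-1/3}\le Cr^{-c}.
\]
This proves the first two bounds. Finally, an avalanche of radius at most $r$ has at most $r+1$ waves~\cite[Section~2.2]{BHJ}, and so it has at most $Cr^3$ topplings. The last bound follows.
\end{proof}

\end{document}
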